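\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbR}{\mathbb R}
\newcommand{\mbC}{\mathbb C}
\newcommand{\mbE}{\mathbb E}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\oH}{\overline H}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Cum}{\mathrm{Cum}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\def\d{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
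\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Universality of the quantum KdV equation]{Universality of the quantum KdV equation and the Gromov--Witten invariants of $\CP^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantization of the KdV hierarchy was constructed by Buryak and Rossi from the double ramification cycles, and Blot and Buryak related it to the Gromov--Witten invariants of $(\CP^1,0,\infty)$ with a Hodge class. The classical KdV equation is universal: it describes long waves in nonlinear chains that need not be integrable. We prove the quantum version of this statement. For a ring of $N$ quantum particles coupled by an arbitrary uniformly convex potential with bounded derivatives of order at least two, the Hamiltonian at low energies is unitarily equivalent to two copies of the quantum KdV Hamiltonian, with an explicit error that is uniform in the Planck constant. For a fixed Planck constant, this gives the low-lying spectrum up to $O(N^{-3}\log N)$ and confirms the level splitting predicted by the theory of nonlinear Luttinger liquids. As a consequence, the transition amplitudes between one phonon and several phonons converge to generating series of the above Gromov--Witten invariants.
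\end{abstract}


\maketitle

\section{Introduction}

The Korteweg--de Vries (KdV) equation plays two very different roles. By the Kontsevich--Witten theorem~\cite{Wit91,Kon92}, it controls the intersection numbers on the moduli spaces of stable curves. By the work of Zabusky and Kruskal~\cite{ZK65}, it describes long waves in the Fermi--Pasta--Ulam chain, whatever the precise form of the interaction. The second statement is now a theorem~\cite{SW00,BP06}, see~\cite{BCM26,HJ26,KL26} for recent results.

\medskip

The first role has a quantum version. Using the double ramification cycles, Buryak and Rossi~\cite{BR16} constructed commuting \emph{quantum KdV Hamiltonians} $\oH_0,\oH_1,\oH_2,\ldots$. We fix their quantization parameter so that $[p_a,p_b]=a\delta_{a+b,0}$. The Hamiltonians then act on
$$
\cB:=\mbC[p_{-1},p_{-2},\ldots],\qquad p_a:=a\frac{\d}{\d p_{-a}}\quad(a>0),\qquad p_0:=0.
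$$
We endow $\cB$ with the grading $\deg p_{-a}:=a$ and with the Hermitian product for which $\la1,1\ra=1$ and $p_a^*=p_{-a}$. The first two Hamiltonians are
$$
\oH_0=\sum_{a\ge1}p_{-a}p_a,\qquad \oH_1=\cC-\frac{\eps^2}{12}\cD,
$$
where
$$
\cC:=\frac12\sum_{a,b\ge1}(p_{-a}p_{-b}p_{a+b}+p_{-a-b}p_ap_b),\qquad \cD:=\sum_{a\ge1}a^2p_{-a}p_a.
$$
Their spectrum was studied in~\cite{Dub16,RY21,vIR24}. Blot~\cite{Blo22} found the one-part double Hurwitz numbers in the associated quantum tau-function. Blot and Buryak~\cite{BB24} explained this by expressing the iterated commutators of the Hamiltonians through the connected stationary Gromov--Witten invariants
\begin{equation}\label{eq:GW}
\Big\la A,\lambda_l\prod_{j=1}^n\tau_{d_j}(\pt),(a_1,\ldots,a_k)\Big\ra^\circ,\qquad A=\sum a_i,
\end{equation}
of $\CP^1$ relative to $0$ and $\infty$. Here $(A)$ and $(a_1,\ldots,a_k)$ are the labeled ramification profiles, $\lambda_l$ is a Hodge class, and the genus is fixed by the dimension constraint.

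\medskip

Does the same quantization play the second role as well? Physicists expect that it does. According to Haldane~\cite{Hal81}, the low-energy spectrum of a one-dimensional quantum fluid is, to leading order, that of a free boson. Its levels are highly degenerate. The theory of \emph{nonlinear Luttinger liquids}~\cite{Roz05,PSC06,IG09,ISG12} predicts that they split like the levels of free fermions with a quadratic dispersion, with an effective mass determined by the equation of state. Pustilnik and Matveev~\cite{PM15} argued that near the classical limit this picture is replaced by the quantum KdV equation, for all systems whose classical limit is described by KdV. See also~\cite{Bur15} for anharmonic chains. These predictions rest on formal expansions, numerics, and exactly solvable models. The rigorous results for non-integrable models that we know of, such as~\cite{NS97,BFM14}, identify the leading Gaussian behavior and do not resolve the splitting.

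\medskip

In this paper, we prove the predictions about the low-lying levels for quantum anharmonic chains. We assume neither integrability nor smallness of the anharmonicity. Let $V\in C^\infty(\mbR)$ satisfy
\begin{equation}\label{eq:V}
\inf V''>0,\qquad \sup|V^{(j)}|<\infty\quad\text{for all $j\ge2$}.
\end{equation}
For $\ell\in\mbR$, consider the operator
$$
H(\ell):=-\frac{\hbar^2}{2}\Delta+\sum_{j\in\mbZ/N}V(\ell+r_j),\qquad r_j:=q_{j+1}-q_j,
$$
on the $L^2$-space of the hyperplane $\sum q_j=0$ in $\mbR^N$. It describes a ring of $N$ particles with mean spacing $\ell$, with the center of mass removed. Denote its lowest eigenvalue by $Ne(\ell)$. Let $H:=H(0)$, $E_0:=Ne(0)$, and let $\Psi_0>0$ be the normalized ground state of $H$. We will see that $e$ is of class $C^3$ with $e''>0$, and we define
$$
v:=\sqrt{e''(0)},\qquad\gamma:=e'''(0),\qquad\kappa:=\frac{\sqrt{\pi\hbar}\,\gamma}{2v^{5/2}N},\qquad\cH:=\frac{N}{2\pi\hbar v}(H-E_0).
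$$
The numbers $v$ and $\gamma$ depend on $V$, $\hbar$, and $N$. The first of them is the speed of sound.

\medskip

Let $\cF:=\cB\otimes\cB$, with one factor for each direction of propagation, and let $\cF_d\subset\cF$ be the subspace of total degree at most $d$. For $n>0$, put $\alpha_n^*:=n^{-1/2}p_{-n}\otimes1$ and $\alpha_{-n}^*:=n^{-1/2}\,1\otimes p_{-n}$. The \emph{phonon modes} of the chain are
$$
x_n:=\sqrt{\frac{v}{\pi\hbar\nu_n}}\sum_je^{-2\pi inj/N}r_j,\qquad\nu_n:=\frac N\pi\left|\sin\frac{\pi n}N\right|,\qquad0<|n|<N/2.
$$
For $N>2d$, we map $\cF_d$ to the states of the chain by
$$
J(\alpha^*_{n_1}\cdots\alpha^*_{n_m}1):=\;{:}x_{-n_1}\cdots x_{-n_m}{:}\,\Psi_0,\qquad\text{where}\quad{:}F{:}\;=\exp\Big(-\sum_{n>0}\frac{\d^2}{\d x_n\d x_{-n}}\Big)F.
$$

\begin{theorem}\label{theorem:main}
Let $V$ satisfy~\eqref{eq:V} and let $d\in\mbZ_{\ge0}$. There exist $C$ and $N_0$, depending only on $V$ and $d$, such that the following holds for all $N\ge N_0$ and all $0<\hbar\le1$.
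\begin{enumerate}
\item The spectral subspace $\cE_d$ of $\cH$ corresponding to $[0,d+\frac12]$ has dimension $\dim\cF_d$.

\smallskip

\item There is a unitary map $U\colon\cF_d\to\cE_d$ such that $\|U-J\|^2\le C\hbar N^{-2}\log N$ and
\begin{equation}\label{eq:main}
\big\|U^*\cH U-(\cK\otimes1+1\otimes\cK)\big\|\le C\left(\frac{\hbar\log N}{N^2}+\frac1{N^4}\right),
\end{equation}
where $\cK:=\oH_0+\kappa\,\cC-\frac{\pi^2}{6N^2}\cD$. If $\gamma\ne0$, then
$$
\cK=\oH_0+\kappa\oH_1\qquad\text{with}\qquad\eps^2=\frac{2\pi^2}{\kappa N^2}=\frac{4\pi^{3/2}v^{5/2}}{\gamma N\sqrt\hbar}.
$$

\smallskip

\item We have $v\ge C^{-1}$ and $|v^2-V''(0)|+|\gamma-V'''(0)|\le C\sqrt\hbar$.
\end{enumerate}
\end{theorem}

\medskip

The nonlinear and the dispersive terms of $\cK$ have orders $\sqrt\hbar/N$ and $1/N^2$. Up to the logarithm, the error in~\eqref{eq:main} is the sum of their squares. Suppose that $V'''(0)\ne0$. By assertion~3, $|\gamma|$ is then bounded away from zero for all $\hbar$ below a constant independent of $N$. If $\hbar$ has order $N^{-2}$, the two terms balance and we obtain the full quantum KdV Hamiltonian. In this regime the operators $U(\oH_j\otimes1)U^*$ and $U(1\otimes\oH_j)U^*$ are approximate integrals of the chain: for each $j$, their commutators with $\cH$ have the order of the error in~\eqref{eq:main}.

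\medskip

If $\hbar$ is fixed, the dispersive term is negligible. The operator $\cC$ is the cut-and-join operator. Its eigenvectors are the Schur polynomials $s_\mu$, and the eigenvalue of $s_\mu$ is $c(\mu):=\sum_{(i,j)\in\mu}(j-i)$ (see, e.g.,~\cite{Dub16}).

\begin{corollary}\label{corollary:levels}
The eigenvalues of $H$ on $\cE_d$, counted with multiplicities, can be labeled by the pairs of partitions $(\mu,\mu')$ with $|\mu|+|\mu'|\le d$ in such a way that
$$
E_{\mu,\mu'}=E_0+\frac{2\pi\hbar v}{N}\big(|\mu|+|\mu'|\big)+\left(\frac{\pi\hbar}{v}\right)^{3/2}\frac{\gamma}{N^2}\big(c(\mu)+c(\mu')\big)+O\left(\frac{\hbar\log N}{N^3}\right).
$$
\end{corollary}

This is the predicted free fermion splitting. Its coefficient agrees with the formula for the effective mass in~\cite[eq.~(3.20)]{PM15}, up to a sign that is absorbed by transposing the partitions.

\medskip

The theorem also gives a physical meaning to the invariants~\eqref{eq:GW}. Denote by $\Phi_{a_1,\ldots,a_k}:=J(p_{-a_1}\cdots p_{-a_k}\otimes1)$ the state of $k$ phonons moving in the same direction, and let $\varsigma(z):=e^{z/2}-e^{-z/2}$.

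\begin{corollary}\label{corollary:GW}
Let $N\to\infty$, and let $\hbar\in(0,1]$ depend on $N$ in such a way that $|\gamma|$ stays bounded away from zero and $\eps^2$ has a finite limit $\eps_\infty^2$. Then for $T\in\mbR$, $a_1,\ldots,a_k\ge1$, and $A=\sum a_i$, we have
$$
\lim e^{iAT/\kappa}\big\la\Phi_A,e^{-iT\cH/\kappa}\Phi_{a_1,\ldots,a_k}\big\ra=A\prod_{j=1}^ka_j\sum_{n,l\ge0}\frac{(-iT)^n(-\eps_\infty^2)^l}{n!}\big\la A,\lambda_l\tau_1(\pt)^n,(a_1,\ldots,a_k)\big\ra^\circ.
$$
If $\eps_\infty=0$, in particular if $\hbar$ is fixed, the limit equals $\prod_{j}\varsigma(-iTAa_j)\big/\varsigma(-iTA)$.
\end{corollary}

The last expression is, up to normalization, the generating series of the one-part double Hurwitz numbers~\cite{GJV05}. For $k=1$, it says that the spectral line of the $A$-th phonon splits into $A$ equidistant lines of equal weight. This is the finite-size form of the rectangular line shape predicted in~\cite{PSC06,ISG12}.

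\medskip

For small $\hbar$, convexity and the bounds on the derivatives are not needed. The next statement includes the Fermi--Pasta--Ulam potential $\frac{r^2}2+a\frac{r^3}3+b\frac{r^4}4$ with $2a^2<9b$, and it covers the regime where $\hbar$ has order $N^{-2}$.

\begin{corollary}\label{corollary:FPU}
Let $V$ be smooth, $V(0)=0$, and $c_0r^2\le V(r)\le C_0e^{C_0|r|}$ for some $c_0,C_0>0$. For $N\ge N_0(V,d)$ and $\hbar\le(\log N)^{-2}$, there are numbers $v$ and $\gamma$ satisfying assertion~3 of Theorem~\ref{theorem:main} for which assertion~1 holds and~\eqref{eq:main} holds with some unitary $U$.
\end{corollary}

\begin{remark}
The level $d$ is fixed as $N\to\infty$. We make no claim about momenta of order one, or about the threshold exponents of~\cite{IG09}.
\end{remark}

\medskip

The proof rests on an expansion of all the cumulants of the phonon modes in imaginary time, one order beyond the Gaussian limit. The path measure of the chain is a gradient interface model. For such models, the Gaussian limit is due to Naddaf and Spencer~\cite{NS97}, third cumulants were bounded in~\cite{CS14} under a restriction on $\sup V''/\inf V''$, and the $C^2$ regularity of the free energy was proved in~\cite{AW22}. We borrow several ideas from this area and from stochastic homogenization: the coupling of Langevin dynamics~\cite{FS97}, used here in the preconditioned form of~\cite{HSV07}; moment bounds for correctors by concentration and absorption~\cite{GO11}, combined with annealed Meyers estimates~\cite{DO20,JO22}; and the Schur complement formula for the averaged resolvent, as in~\cite{Bou18}.

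\subsection{Plan of the paper}

Section~\ref{section:background} collects the facts about the Fock space and the ground state that we need. In Section~\ref{section:proof}, we state the expansion of the cumulants and deduce assertions~1 and~2 of Theorem~\ref{theorem:main} from it. The expansion and assertion~3 are proved in Section~\ref{section:cumulants}, which does not depend on Section~\ref{section:proof}. The corollaries are proved in Section~\ref{section:corollaries}.

\subsection{Notations and conventions}

\begin{itemize}
\item Positive constants $c,C$, and the constants in $O(\cdot)$, may depend on $V$ and on fixed degrees, orders, and exponents. They never depend on $N$, $\hbar$, or the lattice of Section~\ref{section:cumulants}. The number $N$ is assumed to be large in terms of the same data.

\smallskip

\item Estimates of operators are in the operator norm. Hermitian products are antilinear in the first argument.

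\smallskip

\item We write $\mbE$ for the expectation and $\Cum$ for the joint cumulant, extended multilinearly to complex random variables.
\end{itemize}

\section{The Fock space and the ground state}\label{section:background}

\subsection{Matrix elements of the quantum KdV Hamiltonian}

Let $n\ge1$ and $A\ge1$. Formula~(3.1) of~\cite{BB24} with $d_1=\ldots=d_n=1$ states, in our normalization, that the part free of creation operators of the normally ordered commutator
$$
\Big[\ldots\Big[\frac{\d\oH_1}{\d p_{-A}},\oH_1\Big],\ldots,\oH_1\Big]\qquad(\text{$n-1$ brackets})
$$
is equal to
$$
\sum_{k\ge1,\,l\ge0}\frac{(-\eps^2)^l}{k!}\sum_{\substack{a_1,\ldots,a_k\ge1\\\sum a_i=A}}\big\la A,\lambda_l\tau_1(\pt)^n,(a_1,\ldots,a_k)\big\ra^\circ p_{a_1}\cdots p_{a_k}.
$$
We have $A\,\d\oH_1/\d p_{-A}=[p_A,\oH_1]$, and the image of $\oH_1$ is orthogonal to $1$. Therefore
\begin{equation}\label{eq:matrix elements}
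\big\la p_{-A},\oH_1^{\,n}\,p_{-a_1}\cdots p_{-a_k}\big\ra=A\prod_ja_j\sum_{l\ge0}(-\eps^2)^l\big\la A,\lambda_l\tau_1(\pt)^n,(a_1,\ldots,a_k)\big\ra^\circ.
\end{equation}
This also holds for $n=0$, where the only nonzero invariant is $\la A,1,A\ra^\circ=1/A$.

\subsection{The Gaussian model}\label{subsection:Gaussian}

We identify $\cF$ with the polynomial ring in variables $x_n$, $n\ne0$, by sending $\alpha^*_{n_1}\cdots\alpha^*_{n_m}1$ to ${:}x_{-n_1}\cdots x_{-n_m}{:}$. Then $JF=F(x)\Psi_0$, and multiplication by $x_n$ is the operator $\alpha_n+\alpha_{-n}^*$. When working with $\cF_d$, we only use the variables with $|n|\le d$.

\medskip

Let $x^0_n(s)$, $s\in\mbR$, be the centered Gaussian process with $x^0_{-n}=\overline{x^0_n}$ and
$$
\mbE\,x^0_n(s)x^0_{n'}(s')=\delta_{n+n',0}\,e^{-\nu_n|s-s'|}.
$$
The Hermitian product on $\cF$ is that of the $L^2$-space of the law of $x^0(0)$. The process is a reversible Ornstein--Uhlenbeck process with the semigroup $e^{-sL_0}$, where $L_0:=\sum_n\nu_n\alpha_n^*\alpha_n$.

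\subsection{Normalization of the chain}\label{subsection:normalization}

The substitution $(V,\hbar)\mapsto(V/a^2,\hbar/a)$ with $a>0$ does not change $\cH$, $\kappa$, or $x_n$. So we may assume that $|V''-1|\le\delta$ for some $\delta<1$, and that $\eta:=\sqrt\hbar$ is bounded by a constant depending on $V$. We then replace $q$ by $\eta q$ and $\ell$ by $\eta\ell$, and divide the energy by $\hbar$. In these units, which are used in all the proofs below,
$$
H(\ell)=-\frac12\Delta+\sum_jV_\eta(\ell+r_j),\qquad V_\eta(r):=\eta^{-2}V(\eta r)=\frac{r^2}2+W(r),
$$
where
\begin{equation}\label{eq:W}
|W''|\le\delta,\qquad|W^{(j)}|\le C\eta^{j-2}\quad(j\ge2).
\end{equation}
Moreover, $e''(0)=v^2$, $e'''(0)=\eta\gamma$, and
$$
\cH=\frac N{2\pi v}(H-E_0),\qquad x_n=\sqrt{\frac v{\pi\nu_n}}\,X_n,\qquad X_n:=\sum_je^{-2\pi inj/N}r_j.
$$
We put
$$
\vt:=\eta^2N^{-2}\log N.
$$
By assertion~3, we have $c\le v\le C$ and $\kappa=O(\eta/N)$. In particular, $\kappa^2=O(\vt)$.

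\subsection{The ground state measure}

Let $\sqrt N\,y_n$, where $-N/2<n\le N/2$ and $n\ne0$, be the coordinates of $q$ in the orthonormal basis of sines and cosines. The pair $y_{\pm n}$ corresponds to the wave number $2\pi|n|/N$. For a fixed $n$, the pairs $y_{\pm n}$ and $x_{\pm n}$ are related by a linear map that is bounded, together with its inverse, uniformly in $N$. Consider the probability measure $\fm:=\Psi_0^2\,dq$. Integration by parts gives
\begin{equation}\label{eq:Dirichlet}
\la f\Psi_0,\cH f\Psi_0\ra=\frac1{4\pi v}\int|\nabla_yf|^2\,d\fm.
\end{equation}

The operator $H$ is the sum of the harmonic oscillator $-\frac12\Delta+\frac{1-\delta}2\sum r_j^2$ and a convex potential. Hence the ratio of $\Psi_0$ and the ground state of this oscillator is log-concave. This is the argument of~\cite[Section~6]{BL76}: both the Mehler semigroup and multiplication by a log-concave function preserve log-concavity, and one applies the Trotter formula. Computing the ground state of the oscillator, we see that $-\log\Psi_0^2-c\sum|n|y_n^2$ is convex. The standard inequalities for uniformly log-concave measures~\cite{BL76,BGL14} now give
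\begin{align}
&\int\big|f-\mbE_\fm[f\,|\,y_n,\,|n|\le M]\big|^2d\fm\le\frac C{M+1}\int|\nabla_yf|^2d\fm,&&M\ge0,\label{eq:Poincare}\\
&\int|f|^2\log|f|\,d\fm\le C\int|\nabla_yf|^2d\fm,&&\|f\|_{L^2(\fm)}=1,\label{eq:LSI}\\
&\int\exp\Big(\sum t_ny_n\Big)d\fm\le\exp\Big(C\sum t_n^2/|n|\Big),&&t_n\in\mbR.\label{eq:subgaussian}
\end{align}
In the last inequality, we used that the $y_n$ have mean zero by the cyclic symmetry.

\medskip

We also have
\begin{equation}\label{eq:Fisher}
\|\d_{y_n}\Psi_0\|\le C|n|.
\end{equation}
Indeed, differentiating $H\Psi_0=E_0\Psi_0$ and integrating by parts, we get
$$
\la\d_{y_n}\Psi_0,\cH\,\d_{y_n}\Psi_0\ra=\frac N{4\pi v}\int\d_{y_n}^2\Big(\sum_jV_\eta(r_j)\Big)d\fm\le Cn^2.
$$
The vector $\d_{y_n}\Psi_0$ is orthogonal to $\Psi_0$, and $\cH\ge c$ on $\Psi_0^\perp$ by~\eqref{eq:Dirichlet} and~\eqref{eq:Poincare} with $M=0$.

\section{Proof of Theorem~\ref{theorem:main}}\label{section:proof}

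Consider the stationary Markov process with the generator $-\Psi_0^{-1}\cH\Psi_0$ and the invariant measure $\fm$, and let $x_n(s)$ be the value of $x_n$ at time $s$. For $F,F'\in\cF_d$ and $s\ge0$, we have
\begin{equation}\label{eq:FK}
\la JF,e^{-s\cH}JF'\ra=\mbE\,\overline{F(x(s))}F'(x(0)).
\end{equation}
By the cyclic symmetry, the cumulant of $x_{n_1}(s_1),\ldots,x_{n_m}(s_m)$ vanishes unless $N$ divides $\sum n_i$. For fixed $n_i$ and large $N$, this means $\sum n_i=0$. The main ingredient of the proof is the following expansion.

\begin{proposition}\label{proposition:cumulants}
Fix nonzero integers $n_1,\ldots,n_m$ with $\sum n_i=0$. Uniformly in $s_1,\ldots,s_m\in\mbR$,
$$
\Cum\big(x_{n_1}(s_1),\ldots,x_{n_m}(s_m)\big)=O(\vt)+
\begin{cases}
e^{-\nu_{n_1}|s_1-s_2|},&\text{if $m=2$},\\[1mm]
-\kappa\displaystyle\int_\mbR\prod_{i=1}^3\sqrt{\nu_{n_i}}\,e^{-\nu_{n_i}|u-s_i|}\,du,&\text{if $m=3$},\\[1mm]
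0,&\text{if $m\ge4$}.
\end{cases}
$$
\end{proposition}

We postpone the proof to Section~\ref{section:cumulants} and first derive assertions~1 and~2.

\subsection{Approximate eigenvectors}

\begin{lemma}\label{lemma:quasimodes}
There are an isometry $I$ of $\cF_d$ onto $J(\cF_d)$ and a Hermitian operator $L$ on $\cF_d$ such that
$$
I=J+O(\eta/N),\qquad L=\cK\otimes1+1\otimes\cK+O(\vt+N^{-4}),
$$
and
\begin{equation}\label{eq:compression}
I^*e^{-s\cH}I=e^{-sL}+O(\vt),\qquad0\le s\le2.
\end{equation}
\end{lemma}
\begin{proof}
Consider the real polynomial
$$
\cV:=\frac\kappa6\sum_{\substack{n_1+n_2+n_3=0\\0<|n_i|\le d}}\sqrt{\nu_{n_1}\nu_{n_2}\nu_{n_3}}\,x_{n_1}x_{n_2}x_{n_3}.
$$
It is already Wick ordered, because no two of the $n_i$ add up to zero. Expand the right-hand side of~\eqref{eq:FK} in cumulants. By Proposition~\ref{proposition:cumulants}, a term is $O(\vt)$ if it contains a cumulant of order at least four or two cumulants of order three. Comparing the other terms with Wick's formula, we get
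$$
\la JF,e^{-s\cH}JF'\ra=\la F,e^{-sL_0}F'\ra-\int_\mbR\mbE\,\overline{F(x^0(s))}\,\cV(x^0(u))\,F'(x^0(0))\,du+O(\vt).
$$
Let $\cV_d$ and $B$ be the compressions to $\cF_d$ of the operators of multiplication by the real polynomials $\cV$ and $-L_0^{-1}\cV$, respectively. Both are $O(\kappa)$. The operator $L_0$ preserves the degree. So, by the Markov property, the ranges $u<0$, $u>s$, and $0<u<s$ contribute the matrix elements of
$$
e^{-sL_0}B,\qquad B^*e^{-sL_0},\qquad-\int_0^se^{-(s-u)L_0}\cV_d\,e^{-uL_0}du.
$$
By Duhamel's formula,
\begin{equation}\label{eq:Gram}
J^*e^{-s\cH}J=(1+B)^*e^{-s(L_0+\cV_d)}(1+B)+O(\vt)\quad\text{on $\cF_d$}.
\end{equation}

Write $\cV_d=\cV'+\cV''$, where $\cV'$ preserves the total degree and $\cV''$ has matrix elements only between different degrees. In every monomial of $\cV$, two indices $n,n'$ have the same sign, and the third one has absolute value $|n|+|n'|$. Substituting $x_n=\alpha_n+\alpha^*_{-n}$, we obtain
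$$
\cV'=\frac\kappa2\sum_{nn'>0}\sqrt{\nu_n\nu_{n'}\nu_{n+n'}}\,\big(\alpha^*_{n+n'}\alpha_n\alpha_{n'}+\alpha_n^*\alpha_{n'}^*\alpha_{n+n'}\big).
$$
Put $L:=L_0+\cV'$. It has the required form, because $\nu_n=|n|-\frac{\pi^2|n|^3}{6N^2}+O(N^{-4})$ and $|\kappa|N^{-2}\le\kappa^2+N^{-4}$.

\medskip

The eigenvalues of $L_0$ in different degrees differ by at least $\frac12$. Hence there is an anti-Hermitian operator $Z=O(\kappa)$ with $[L_0,Z]=-\cV''$, and then $e^{-Z}(L_0+\cV_d)e^Z=L+O(\kappa^2)$. By~\eqref{eq:Gram}, the map $J_1:=J(1+B)^{-1}e^Z$ satisfies $J_1^*e^{-s\cH}J_1=e^{-sL}+O(\vt)$. In particular, $J_1^*J_1=1+O(\vt)$, and we take $I:=J_1(J_1^*J_1)^{-1/2}$.
\end{proof}

Let $S:=e^{-\cH}$, and let $P$ be the orthogonal projection onto $\cE_d$. Expanding the product $(SI-Ie^{-L})^*(SI-Ie^{-L})$ and using~\eqref{eq:compression} with $s=1,2$, we get
\begin{equation}\label{eq:defect}
SI-Ie^{-L}=O(\sqrt\vt).
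\end{equation}
Thus $(1-P)I=S(1-P)Ie^L+O(\sqrt\vt)$. Since $\|S(1-P)\|\le e^{-d-1/2}$ and $\|e^L\|\le e^{d+1/4}$, it follows that
\begin{equation}\label{eq:leak}
(1-P)I=O(\sqrt\vt).
\end{equation}
In particular, $\dim\cE_d\ge\dim\cF_d$.

\subsection{Proving assertion 1}

It remains to exclude other states of low energy. Suppose that $\dim\cE_d>\dim\cF_d$ along a sequence of pairs $(N,\eta)$ with $N\to\infty$. Choose unit vectors $f_N\Psi_0\in\cE_d$ orthogonal to $J(\cF_d)$. By~\eqref{eq:Dirichlet}, $\int|\nabla_yf_N|^2d\fm\le C$.

\medskip

Let $F\in\cF$ be homogeneous of degree $d'>d$. Formula~\eqref{eq:defect} with $d'$ in place of $d$ gives $(S-e^{-d'})JF\to0$. Since $S\ge e^{-d-1/2}$ on $\cE_d$, we get $PJF\to0$. Hence $\la JF,f_N\Psi_0\ra\to0$ for every $F\in\cF$, and therefore
\begin{equation}\label{eq:moments}
\int Q(y)f_N\,d\fm\to0\qquad\text{for every fixed polynomial $Q$}.
\end{equation}

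By Jensen's inequality for the probability measure $|f_N|^2\fm$ and by~\eqref{eq:LSI},
$$
\log\|f_N\|_{L^1(\fm)}\ge-\int|f_N|^2\log|f_N|\,d\fm\ge-C.
$$
Let $u_N$ be the Lebesgue density of the push-forward of the complex measure $f_N\fm$ to the space $\mbR^{2M}$ of the coordinates $y_n$ with $|n|\le M$. Its $L^1$-norm is the $L^1(\fm)$-norm of the conditional expectation of $f_N$. By~\eqref{eq:Poincare}, we can fix $M$ so large that
\begin{equation}\label{eq:mass}
\|u_N\|_{L^1(\mbR^{2M})}\ge c.
\end{equation}

The Cauchy--Schwarz inequality and~\eqref{eq:Fisher} give
$$
\|\d_{y_n}u_N\|_{L^1}\le\|\d_{y_n}f_N\|_{L^2(\fm)}+2\|\d_{y_n}\Psi_0\|\le C,\qquad|n|\le M.
$$
Similarly, \eqref{eq:subgaussian} gives $\int e^{|y|}|u_N|\,dy\le C$. By the Rellich theorem, a subsequence of $u_N$ converges in $L^1(\mbR^{2M})$, and with all its moments, to a function $u$ with $\int e^{|y|}|u|\,dy<\infty$. All the moments of $u$ vanish by~\eqref{eq:moments}. Its Fourier transform is real analytic, so $u=0$. This contradicts~\eqref{eq:mass}.

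\subsection{Proving assertion 2}

By~\eqref{eq:leak}, $I^*PI=1+O(\vt)$. So $U:=PI(I^*PI)^{-1/2}$ is an isometry of $\cF_d$ into $\cE_d$, and it is onto by assertion~1. We have $U=I+O(\sqrt\vt)=J+O(\sqrt\vt)$. Using~\eqref{eq:leak} twice, we get
$$
I^*PSPI=I^*SI-\big((1-P)I\big)^*S(1-P)I=e^{-L}+O(\vt).
$$
Hence $e^{-U^*\cH U}=U^*SU=e^{-L}+O(\vt)$. The logarithm is Lipschitz on the Hermitian matrices that are bounded from below by a fixed positive constant. Therefore $U^*\cH U=L+O(\vt)$, which gives~\eqref{eq:main}.

\section{Proof of Proposition~\ref{proposition:cumulants}}\label{section:cumulants}

\subsection{Discretization of time}\label{subsection:lattice}

Let $0<\tau\le1$, and let $\beta\ge N$ be a multiple of $\tau$. Consider the finite group $\Lambda:=(\tau\mbZ/\beta\mbZ)\times(\mbZ/N)$ with mass $\tau$ at each point, so that $|\Lambda|=\beta N$. Its characters are $e_\xi(t,j):=e^{i(\omega t+kj)}$, where $\xi=(\omega,k)$, $|\omega|\le\pi/\tau$, and $|k|\le\pi$. The norm $|\xi|$ is computed for this representative. Each point of the dual group $\Lambda^*$ has mass $|\Lambda|^{-1}$. We use the same letter for a function on $\Lambda^*$ and for the corresponding Fourier multiplier. Put
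$$
\Pi(\xi):=\frac{\hat k^2}{\hat\omega^2+\hat k^2},\qquad\Pi(0):=0,\qquad\hat k:=2\sin\frac k2,\qquad\hat\omega:=\frac2\tau\sin\frac{\tau\omega}2.
$$
Let $\Pi_\xi:=e_{-\xi}\Pi e_\xi$ be the multiplier $\Pi(\cdot+\xi)$, and let $\rho(\xi):=|\xi|+1/N$.

\medskip

The image of $\Pi$ consists of the functions with zero sum over each time slice. On the real functions $r$ in this image, consider the measure
\begin{equation}\label{eq:Gibbs}
\frac1{Z(\ell,f)}\exp\left(-\int_\Lambda\Big(\frac12r\,\Pi^{-1}r+W(r+\ell)-fr\Big)\right)dr,\qquad f\colon\Lambda\to\mbR,
\end{equation}
of total mass one, and let $e_\Lambda(\ell):=\ell^2/2-|\Lambda|^{-1}\log Z(\ell,0)$. In terms of $q$, the quadratic form $\int r\,\Pi^{-1}r$ has the symbol $\hat\omega^2+\hat k^2$. So for $f=0$, the measure~\eqref{eq:Gibbs} is the Trotter approximation to the path measure of $e^{-\beta H(\ell)}$. Fix $N$ and $\eta$, and let first $\tau\to0$ and then $\beta\to\infty$. By the Feynman--Kac formula~\cite{Sim79}, $e_\Lambda(\ell)-e_\Lambda(0)\to e(\ell)-e(0)$. For $\ell=0$, the joint moments of $r$ at times $t_i$ (rounded to multiples of $\tau$) converge to those of the process of Section~\ref{section:proof} at times $s_i=2\pi vt_i/N$. It is thus sufficient to prove estimates that are uniform in $\Lambda$.

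\begin{lemma}\label{lemma:multiplier}
Let $\Omega$ be a probability space.
\begin{enumerate}
\item The norms of $\Pi$ on $L^p(\Lambda)$ and on $L^2(\Lambda;L^q(\Omega))$ are at most $1+o(1)$ as $p\downarrow2$ and $q\uparrow2$, uniformly in $\Lambda$.

\smallskip

\item For $2\le p\le4$, the norm of $\Pi\colon L^p(\Lambda)\to L^\infty(\Lambda)$ is at most $C$.

\smallskip

\item With $\rho=\rho(\xi)$, we have
$$
\int_{\Lambda^*}\big(|\Pi_\xi-\Pi|^2+|\Pi_\xi+\Pi_{-\xi}-2\Pi|\big)\le C\rho^2\log(2+1/\rho).
$$
\end{enumerate}
The first two statements also hold for each $\Pi_\xi$.
\end{lemma}
\begin{proof}
Denote $D:=\hat\omega^2+\hat k^2$.

\smallskip

\emph{1}. By~\cite[Theorem~1]{BaB07}, for a symmetric L\'evy measure $\varpi$ on $\mbR^2$ and an even function $\phi$ with $|\phi|\le1$, the symbol
$$
\frac{\int(1-\cos\xi\cdot z)\phi(z)\varpi(dz)}{\int(1-\cos\xi\cdot z)\varpi(dz)}
$$
is a multiplier on $L^p(\mbR^2)$ of norm at most $\max(p-1,\frac1{p-1})$. The symbol $\Pi$ has this form, with masses $\tau^{-2}$ at $(\pm\tau,0)$ and $1$ at $(0,\pm1)$. Since $e^{-tD}$ is a contraction on $L^p$, the continuous periodic symbols $(1-e^{-tD})\Pi$ have norm at most $6$ for $p=4$ and $p=\frac43$. By de Leeuw's periodization and restriction theorems~\cite{dL65}, the same bound holds on $L^p(\Lambda)$, and we let $t\to\infty$.

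By the Marcinkiewicz--Zygmund theorem, $\Pi$ is then bounded on $L^4(\Lambda;L^2(\Omega))$. By Fubini's theorem, it is bounded on $L^{4/3}(\Lambda;L^{4/3}(\Omega))$. Complex interpolation~\cite[Section~5.1]{BeL76} gives a uniform bound on $L^2(\Lambda;L^{8/5}(\Omega))$. It remains to interpolate with the case $p=q=2$, where the norm is at most $1$.

\smallskip

\emph{2}. We have $\Pi=(1+D)^{-1}(\Pi+\hat k^2)$. The second factor is bounded on $L^p$. The first one has a nonnegative kernel of integral $1$, which is bounded by $\int_{\Lambda^*}(1+\hat\omega^2)^{-1}\le C$.

\smallskip

\emph{3}. For $t\ge1/N$, the set $\{|\zeta|\le t\}\subset\Lambda^*$ has measure at most $C\min(t^2,t)$. So the region $|\zeta|\le2\rho$ contributes $O(\rho^2)$. On the continuous torus, we have $D(\zeta)\ge c|\zeta|^2$, and the derivatives of order $j\le2$ of $D$ and $\hat k^2$ are $O(|\zeta|^{2-j})$. Hence $|\nabla\Pi|^2+|\nabla^2\Pi|\le C|\zeta|^{-2}$. In the region $|\zeta|>2\rho$, the integrand is therefore at most $C\rho^2|\zeta|^{-2}$, and we sum over dyadic annuli.
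\end{proof}

\subsection{The Langevin equation}

Let $\mathsf B_\sigma$, $\sigma\in\mbR$, be a two-sided standard Brownian motion in the real Euclidean space $L^2(\Lambda)$, defined on a probability space $\Omega$. The variable $\sigma$ is an auxiliary time. Put
$$
w_\sigma:=\sqrt2\int_{-\infty}^\sigma e^{\sigma'-\sigma}\,\Pi^{1/2}d\mathsf B_{\sigma'},\qquad(KF)_\sigma:=\int_0^\infty e^{-u}F_{\sigma-u}\,du,\qquad(K^*F)_\sigma:=\int_0^\infty e^{-u}F_{\sigma+u}\,du.
$$
Consider the equation
\begin{equation}\label{eq:Langevin}
r+K\Pi W'(r+\ell)=w+\Pi f.
\end{equation}
Fix $0<a<1-\delta$. In the norm $\sup_\sigma e^{-a|\sigma|}\|r_\sigma\|_{L^2(\Lambda)}$, the map $r\mapsto K\Pi W'(r+\ell)$ has Lipschitz constant at most $\delta/(1-a)<1$. So almost surely~\eqref{eq:Langevin} has a unique solution of finite norm. It is a stationary solution of
$$
dr=-\big(r+\Pi W'(r+\ell)-\Pi f\big)d\sigma+\sqrt2\,\Pi^{1/2}d\mathsf B.
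$$
This is the Langevin equation for~\eqref{eq:Gibbs} with the mobility $\Pi$. It preserves this measure, and two solutions driven by the same noise approach each other exponentially. Hence $r_\sigma$ has the law~\eqref{eq:Gibbs}.

\medskip

Put $b:=W''(r+\ell)$. On bounded paths in $L^2(\Lambda)$, the linearization $1+K\Pi b$ of~\eqref{eq:Langevin} has an inverse of norm at most $(1-\delta)^{-1}$. By~\eqref{eq:W} and the implicit function theorem, $r$ depends smoothly on $\ell$, on $f$, and on bounded perturbations of $w$, and all the derivatives are bounded. These bounds depend on $\Lambda$. We use them only to justify differentiation and to know that the norms below are finite.

\subsection{Stationary fields}

From now on, all quantities are evaluated at $f=0$, and all estimates are uniform in $\ell$. A \emph{stationary field} is a family of complex random variables of the form $F_\sigma(z)=\Phi\big(w_{\sigma+\cdot}(z+\cdot)\big)$, where $\sigma\in\mbR$, $z\in\Lambda$, and $\Phi$ is measurable. The numbers $\mbE F:=\mbE F_\sigma(z)$ and $\|F\|_s:=\|F_\sigma(z)\|_{L^s(\Omega)}$ do not depend on $(\sigma,z)$. The operators $K$, $K^*$, and $\Pi_\xi$ act on stationary fields and commute with each other and with $\mbE$. They are contractions for $\|\cdot\|_2$. For $\Pi_\xi$, this follows by averaging over $z$ and using the Plancherel identity. With respect to the bilinear form $(F,F'):=\mbE(FF')$, the transpose of $K\Pi_\xi$ is $K^*\Pi_{-\xi}$.

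\medskip

We call $F$ \emph{admissible} if $\Phi$ is bounded and has a bounded derivative with respect to bounded perturbations of $w$. The bounds may depend on $\Lambda$. The fields $W^{(j)}(r+\ell)$ with $j\ge2$ are admissible. Admissible fields form an algebra. It is preserved by $K\Pi_\xi$ and, in view of the Neumann series, by $(1+K\Pi_\xi b)^{-1}$.

\medskip

For a real $\psi\in L^2(\Omega\times\mbR\times\Lambda)$, denote by $D_\psi$ the pathwise derivative along the shift $d\mathsf B\mapsto d\mathsf B+\psi\,d\sigma$. Thus $D_\psi w=\sqrt2K\Pi^{1/2}\psi$. For $s\ge2$, define
$$
[F]_s:=\sup_{\sigma\in\mbR,\ \|\psi\|\le1}\|D_\psi F_\sigma\|_{L^2(\Lambda;L^q(\Omega))},\quad\text{where }\frac1q=\frac12+\frac1s,\qquad\cN_s(F):=\|F\|_s+[F]_s.
$$
These seminorms increase with $s$, and H\"older's inequality gives
\begin{equation}\label{eq:product}
[FF']_s\le\|F\|_{2s}[F']_{2s}+[F]_{2s}\|F'\|_{2s},\qquad\cN_s(FF')\le\cN_{2s}(F)\cN_{2s}(F').
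\end{equation}
By the Cauchy--Schwarz inequality, $\|D_\psi w_\sigma\|_{L^2(\Lambda\times\Omega)}\le\|\psi\|$. Differentiating~\eqref{eq:Langevin}, we obtain
\begin{equation}\label{eq:Dr}
\sup_\sigma\|D_\psi r_\sigma\|_{L^2(\Lambda\times\Omega)}\le\frac{\|\psi\|}{1-\delta},\qquad\text{and so}\qquad[W^{(j)}(r+\ell)]_s\le C\eta^{j-1}\quad(j\ge2).
\end{equation}

For any multiplier $M$ and any admissible $F$, we have
\begin{equation}\label{eq:concentration}
\|M(F-\mbE F)\|_s\le C\|M\|_{L^2(\Lambda^*)}[F]_s.
\end{equation}
To see this, let $X$ be the real or the imaginary part of $(MF)_0(0)$, and let $\nabla X\in L^2(\mbR\times\Lambda)$ be its Cameron--Martin gradient. The kernel of $M$ has $L^2$-norm $\|M\|_{L^2(\Lambda^*)}$. So the inequalities of Minkowski and Cauchy--Schwarz give
$$
\|D_\psi X\|_{L^q(\Omega)}\le\|M\|_{L^2(\Lambda^*)}[F]_s\|\psi\|.
$$
For $\psi=|\nabla X|^{s/2-1}\nabla X$, the ratio $\|D_\psi X\|_{L^q}/\|\psi\|$ equals $\||\nabla X|\|_{L^s}$. Now~\eqref{eq:concentration} follows from the Gaussian inequality $\|X-\mbE X\|_{L^s}\le C\||\nabla X|\|_{L^s}$, see~\cite{Pis86,Bog98}.

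\medskip

The next lemma is the reason why $\delta$ does not have to be small.

\begin{lemma}\label{lemma:resolvent}
Let $s$ be large enough in terms of $\delta$, let $\xi\in\Lambda^*$, and let $F$ be admissible. Then the admissible solution of
\begin{equation}\label{eq:linear}
u+K\Pi_\xi(bu)=K\Pi_\xi F
\end{equation}
satisfies
$$
[u]_s\le C\big([F]_s+\eta\|u\|_s\big),\qquad\cN_s(u)\le C\cN_s(F).
$$
The same holds with $K^*$ in place of $K$.
\end{lemma}
\begin{proof}
Fix $\theta\in(\delta,1)$. By Lemma~\ref{lemma:multiplier}, we can choose $p\in(2,4]$ and then $s\ge p$ large enough, so that $\delta\Pi$ has norm at most $\theta$ on $L^p(\Lambda)$ and on $L^2(\Lambda;L^q(\Omega))$. Differentiating~\eqref{eq:linear}, we get
$$
D_\psi u+K\Pi_\xi(bD_\psi u)=K\Pi_\xi\big(D_\psi F-uD_\psi b\big).
$$
By H\"older's inequality, stationarity, and~\eqref{eq:Dr}, the norm of $(uD_\psi b)_\sigma$ in $L^2(\Lambda;L^q(\Omega))$ is at most $C\eta\|u\|_s\|\psi\|$. Taking the supremum over $\sigma$ and absorbing the second term on the left, we get the first estimate. For the field $y:=F-bu$, which satisfies $u=K\Pi_\xi y$, we deduce
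\begin{equation}\label{eq:y}
[y]_s\le C\big([F]_s+\|u\|_s\big),\qquad\|y\|_2\le(1-\delta)^{-1}\|F\|_2.
\end{equation}

It remains to bound $\|u\|_s$. We split $\Pi_\xi$ into an operator of finite range and a remainder. For $2\le R\le N/4$, let $\phi$ be the function $\max(1-|z|/R,0)$ normalized in $L^2(\Lambda)$. Then $\varpi:=|\widehat\phi(\zeta)|^2d\zeta$ is a probability measure on $\Lambda^*$. The Plancherel identity for the discrete gradient of $\phi$ gives $\int|\zeta|^2d\varpi\le CR^{-2}$. Put
$$
\Pi':=\int\Pi_{\xi+\zeta}\,d\varpi(\zeta),\qquad\Pi'':=\Pi_\xi-\Pi'.
$$
The operator $\Pi'$ satisfies the same bounds $L^p\to L^p$ and $L^p\to L^\infty$ as $\Pi$. Its kernel is the kernel of $\Pi_\xi$ multiplied by $\phi*\phi$, so it is supported in $|z|\le2R$. We have $\rho^2\log(2+1/\rho)\le C(\rho^2+R^{-2})\log R$ for all $\rho>0$. So Jensen's inequality and part~3 of Lemma~\ref{lemma:multiplier} give $\|\Pi''\|^2_{L^2(\Lambda^*)}\le CR^{-2}\log R$. Let $Y:=K\Pi''y$. Since $|\Pi''(0)|\le1$, formulas~\eqref{eq:concentration} and~\eqref{eq:y} imply
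\begin{equation}\label{eq:Y}
\|Y\|_s\le C\|F\|_2+CR^{-1}\sqrt{\log R}\,\big([F]_s+\|u\|_s\big).
\end{equation}

From $u=K\Pi'y+Y$, we obtain
$$
u-Y=\sum_{n\ge0}(-K\Pi'b)^nK\Pi'G,\qquad G:=F-bY.
$$
The value of the $n$-th term at the origin is, up to sign, the average of
$$
\big(\Pi'b_{\sigma_1}\Pi'\cdots b_{\sigma_n}\Pi'G_{\sigma_{n+1}}\big)(0)
$$
over a deterministic probability distribution of $(\sigma_1,\ldots,\sigma_{n+1})$. This expression involves $G$ only in the ball $\Lambda_n$ of radius $2(n+1)R$, so it is bounded by $C\theta^n\|G_{\sigma_{n+1}}\|_{L^p(\Lambda_n)}$. Since $s\ge p$, Minkowski's inequality bounds its $L^s(\Omega)$-norm by $C\theta^n\big((n+1)R\big)^{2/p}\|G\|_s$. Summing over $n$ and using~\eqref{eq:Y}, we get
$$
\|u\|_s\le CR^{2/p}\cN_s(F)+CR^{2/p-1}\sqrt{\log R}\,\|u\|_s,
$$
where $C$ does not depend on $R$. Since $p>2$, we can fix $R$ such that the coefficient of $\|u\|_s$ on the right is at most $\frac12$. This proves the lemma for $N\ge4R$. We used only that $K$ is an average of shifts in $\sigma$, so the proof also applies to $K^*$.
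\end{proof}

\subsection{The cumulants of plane waves}

Cumulants are derivatives of $\mbE r$ with respect to $f$. Fix $\xi_1,\ldots,\xi_m\in\Lambda^*$. For a nonempty $I\subset\{1,\ldots,m-1\}$, put $\xi_I:=\sum_{i\in I}\xi_i$. Write the mixed derivative of $r$ at $f=0$ in the directions $e_{\xi_i}$, $i\in I$, extended by complex multilinearity, as $e_{\xi_I}u_I$. Differentiating~\eqref{eq:Langevin}, we see that $u_I$ solves~\eqref{eq:linear} with $\xi=\xi_I$ and
\begin{equation}\label{eq:sources}
F=
\begin{cases}
1,&\text{if $|I|=1$},\\
-\displaystyle\sum_{\mathcal P}W^{(|\mathcal P|+1)}(r+\ell)\prod_{I'\in\mathcal P}u_{I'},&\text{if $|I|\ge2$},
\end{cases}
\end{equation}
where $\mathcal P$ runs over the partitions of $I$ into at least two blocks. By induction, $u_I$ is an admissible stationary field. Hence
\begin{equation}\label{eq:Gamma}
\Cum\Big(\int_\Lambda e_{\xi_1}r,\ldots,\int_\Lambda e_{\xi_m}r\Big)=|\Lambda|\,\delta_{\xi_1+\cdots+\xi_m,0}\,\Gamma_m(\xi_1,\ldots,\xi_{m-1}),\qquad\Gamma_m:=\mbE u_{\{1,\ldots,m-1\}}.
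\end{equation}

Let $h_\xi:=(1+K\Pi_\xi b)^{-1}1$. Then $u_{\{i\}}=\Pi(\xi_i)h_{\xi_i}$, and $h_\xi-1$ solves~\eqref{eq:linear} with $F=-b$. By Lemma~\ref{lemma:resolvent} and~\eqref{eq:Dr},
\begin{equation}\label{eq:h}
\|h_\xi\|_s\le C,\qquad[h_\xi]_s\le C\eta
\end{equation}
for every $s$. Induction on $|I|$, using Lemma~\ref{lemma:resolvent} together with~\eqref{eq:W}, \eqref{eq:product}, \eqref{eq:Dr}, and~\eqref{eq:sources}, gives $\cN_s(u_I)\le C\eta^{|I|-1}\prod_{i\in I}\Pi(\xi_i)$ for every $s$. In particular,
\begin{equation}\label{eq:all cumulants}
|\Gamma_m(\xi_1,\ldots,\xi_{m-1})|\le C\eta^{m-2}\prod_{i=1}^{m-1}\Pi(\xi_i).
\end{equation}

For $m=2,3$, we need exact formulas. On square integrable stationary fields, let $A_\xi:=K\Pi_\xi(1-\mbE)$, and put
$$
\chi_\xi:=(1+A_\xi b)^{-1}1,\qquad\Sigma(\xi):=\mbE(b\chi_\xi).
$$
Then $\mbE\chi_\xi=1$ and $|\Sigma(\xi)|\le\delta/(1-\delta)$. Moreover, $\chi_\xi+K\Pi_\xi(b\chi_\xi)=1+\Pi(\xi)\Sigma(\xi)$, so that $\chi_\xi=\big(1+\Pi(\xi)\Sigma(\xi)\big)h_\xi$. Taking the expectation, we get $|1+\Pi(\xi)\Sigma(\xi)|\ge c$ and
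\begin{equation}\label{eq:Gamma2}
\Gamma_2(\xi)=\frac{\Pi(\xi)}{1+\Pi(\xi)\Sigma(\xi)},\qquad u_{\{i\}}=\Gamma_2(\xi_i)\chi_{\xi_i}.
\end{equation}
Note that $\chi_0=h_0$. By~\eqref{eq:h}, \eqref{eq:product}, and~\eqref{eq:Dr},
\begin{equation}\label{eq:chi}
\|\chi_\xi\|_s\le C,\qquad[b\chi_0]_s\le C\eta.
\end{equation}
Define $h^*_\xi$ and $\chi^*_\xi$ in the same way with $K^*$ in place of $K$. They satisfy the same bounds.

\medskip

If $u$ solves~\eqref{eq:linear}, then $y=F-bu$ satisfies $(1+bK\Pi_\xi)y=F$. Transposing, we get
\begin{equation}\label{eq:transpose}
\mbE(F-bu)=(h^*_{-\xi},F),\qquad\mbE u=\Pi(\xi)(h^*_{-\xi},F).
\end{equation}
The case $F=1$ shows that $\Pi(\xi)\mbE h^*_{-\xi}=\Gamma_2(\xi)$. Since $h^*_{-\xi}=(\mbE h^*_{-\xi})\chi^*_{-\xi}$, we conclude that $\mbE u=\Gamma_2(\xi)(\chi^*_{-\xi},F)$. The function $\Gamma_2$ is even, because the covariance is symmetric. So for $\xi_1+\xi_2+\xi_3=0$,
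\begin{equation}\label{eq:Gamma3}
\Gamma_3(\xi_1,\xi_2)=-\Gamma_2(\xi_1)\Gamma_2(\xi_2)\Gamma_2(\xi_3)\,\mbE\big(W'''(r+\ell)\chi_{\xi_1}\chi_{\xi_2}\chi^*_{\xi_3}\big).
\end{equation}

\subsection{Proving assertion 3}

We have $e_\Lambda'(\ell)=\ell+\mbE W'(r+\ell)$. By~\eqref{eq:Langevin}, $\d_\ell(r+\ell)=\chi_0$. The derivatives $\d_\ell^2r$ and $\d_\ell^3r$ solve~\eqref{eq:linear} with $\xi=0$ and with
$$
F=-W'''\chi_0^2\qquad\text{and}\qquad F=-W^{(4)}\chi_0^3-3W'''\chi_0\,\d_\ell^2r,
$$
respectively. Using the first identity in~\eqref{eq:transpose} and Lemma~\ref{lemma:resolvent}, we obtain
\begin{equation}\label{eq:state}
e_\Lambda''=1+\Sigma(0),\qquad e_\Lambda'''=\mbE\big(W'''(r+\ell)\chi_0^2\chi_0^*\big)=O(\eta),\qquad e_\Lambda^{(4)}=O(\eta^2).
\end{equation}
These bounds are uniform in $\ell$ and $\Lambda$. By the Arzel\`a--Ascoli theorem, $e$ is of class $C^3$, and in the limit of Section~\ref{subsection:lattice} we have $e_\Lambda''(0)\to v^2$ and $e_\Lambda'''(0)\to\eta\gamma$.

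\medskip

Since $\int_\Lambda r=0$, the function $\int_\Lambda V_\eta(r+\ell)-\frac{1-\delta}2|\Lambda|\ell^2$ is jointly convex in $(r,\ell)$. So is the kinetic term $\frac12\int_\Lambda r(\Pi^{-1}-1)r$. Marginals of log-concave functions are log-concave~\cite{BL76}, and therefore $e_\Lambda''\ge1-\delta$. In particular, $v^2\ge1-\delta$.

\medskip

From now on, $\ell=0$. The operator $\Pi$ annihilates constants, so~\eqref{eq:Langevin} gives $\|r\|_2\le(1-\delta)^{-1}\|w\|_2$, and $\|w\|_2^2=\int_{\Lambda^*}\Pi\le C$. By~\eqref{eq:concentration} and~\eqref{eq:chi}, $\|\chi_0-1\|_2=\|A_0(b\chi_0)\|_2\le C\eta$, and the same holds for $\chi_0^*$. We can rewrite~\eqref{eq:state} as
$$
e_\Lambda''(0)=\mbE\big(V''(\eta r)\chi_0\big),\qquad\eta^{-1}e_\Lambda'''(0)=\mbE\big(V'''(\eta r)\chi_0^2\chi_0^*\big).
$$
By H\"older's inequality, these numbers are $V''(0)+O(\eta)$ and $V'''(0)+O(\eta)$. This proves assertion~3.

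\subsection{Expansion at low frequencies}

Let $T_\xi:=b(1+A_\xi b)^{-1}$ and $\Delta_\xi:=A_\xi-A_0$. Then $\|T_\xi\|\le C$, $\Sigma(\xi)=(1,T_\xi1)$, and the resolvent identity gives
$$
T_\xi=T_0-T_0\Delta_\xi T_0+T_0\Delta_\xi T_\xi\Delta_\xi T_0,\qquad\chi_\xi-\chi_0=-(1+A_\xi b)^{-1}\Delta_\xi(b\chi_0).
$$
We have $T_01=b\chi_0$ and $T_0^t1=b\chi_0^*$, where $t$ denotes the transpose. By~\eqref{eq:concentration}, \eqref{eq:chi}, and part~3 of Lemma~\ref{lemma:multiplier}, the norms $\|\Delta_\xi(b\chi_0)\|_2$ and $\|\Delta_\xi^t(b\chi_0^*)\|_2$ are $O\big(\eta\rho(\xi)\sqrt{\log N}\big)$. Hence
\begin{gather}
\|\chi_\xi-\chi_0\|_2+\|\chi^*_\xi-\chi^*_0\|_2\le C\eta\rho(\xi)\sqrt{\log N},\label{eq:chi difference}\\
\Sigma(\xi)=\Sigma(0)-\big(b\chi_0^*,\Delta_\xi(b\chi_0)\big)+O\big(\eta^2\rho(\xi)^2\log N\big).\label{eq:Sigma expansion}
\end{gather}

Suppose that $\Pi(\xi)\ne0$. Since $\Gamma_2$ is even, \eqref{eq:Gamma2} gives $\Sigma(\xi)=\Sigma(-\xi)$. Average~\eqref{eq:Sigma expansion} over $\pm\xi$. In the middle term, $\Delta_\xi$ is then replaced by $KM(1-\mbE)$, where $M:=\frac12(\Pi_\xi+\Pi_{-\xi})-\Pi$ is real and even. Write $M=M_1M_2$ with even $M_1,M_2$ and $|M_1|=|M_2|=|M|^{1/2}$. By~\eqref{eq:concentration} and~\eqref{eq:chi}, the middle term is at most
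$$
\|M_1(1-\mbE)(b\chi_0^*)\|_2\,\|M_2(1-\mbE)(b\chi_0)\|_2\le C\eta^2\int_{\Lambda^*}|M|.
$$
By part~3 of Lemma~\ref{lemma:multiplier}, we get $\Sigma(\xi)=\Sigma(0)+O\big(\eta^2\rho(\xi)^2\log N\big)$. Now~\eqref{eq:Gamma2} and~\eqref{eq:state} give
\begin{equation}\label{eq:two point}
\Gamma_2(\xi)=G(\xi)+O\big(\eta^2\Pi(\xi)^2\rho(\xi)^2\log N\big),\qquad G(\xi):=\frac{\hat k^2}{\hat\omega^2+e_\Lambda''(0)\hat k^2}.
\end{equation}
Similarly, \eqref{eq:chi}, \eqref{eq:state}, \eqref{eq:chi difference}, and H\"older's inequality with exponents $2,4,4$ give
\begin{equation}\label{eq:vertex}
\mbE\big(W'''(r)\chi_{\xi_1}\chi_{\xi_2}\chi^*_{\xi_3}\big)=e_\Lambda'''(0)+O\Big(\eta^2\sqrt{\log N}\sum_{i=1}^3\rho(\xi_i)\Big).
\end{equation}

\subsection{Summation over the frequencies}

Let $\xi_i:=(\omega_i,-2\pi n_i/N)$. By Fourier inversion in time and~\eqref{eq:Gamma},
\begin{equation}\label{eq:sharp time}
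\Cum\big(X_{n_1}(t_1),\ldots,X_{n_m}(t_m)\big)=N\beta^{1-m}\sum_{\omega_1+\cdots+\omega_m=0}e^{-i\sum_j\omega_jt_j}\,\Gamma_m(\xi_1,\ldots,\xi_{m-1}),
\end{equation}
where the $\omega_i$ are added modulo $2\pi/\tau$. Since the $n_i$ are fixed, $\Pi(\xi_i)\le C(1+N^2\omega_i^2)^{-1}$ and $\rho(\xi_i)\le C(|\omega_i|+1/N)$. Recalling that $\beta\ge N$, we get
\begin{equation}\label{eq:sums}
\beta^{-1}\sum_{\omega_i}\Pi(\xi_i)\le\frac CN,\qquad\Pi(\xi_i)\rho(\xi_i)^2\le\frac C{N^2},\qquad\Pi(\xi_i)\rho(\xi_i)\le\frac CN.
\end{equation}

For $m\ge4$, \eqref{eq:all cumulants} and~\eqref{eq:sums} bound~\eqref{eq:sharp time} by $C(\eta/N)^{m-2}=O(\vt)$.

\medskip

For $m=2$, \eqref{eq:two point} and~\eqref{eq:sums} give $\Gamma_2(\xi_i)=G(\xi_i)+O(\vt\,\Pi(\xi_i))$. So replacing $\Gamma_2$ by $G$ changes~\eqref{eq:sharp time} by $O(\vt)$.

\medskip

For $m=3$, the same estimate together with~\eqref{eq:Gamma3}, \eqref{eq:vertex}, and~\eqref{eq:sums} gives
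$$
\Gamma_3(\xi_1,\xi_2)=-e_\Lambda'''(0)G(\xi_1)G(\xi_2)G(\xi_3)+O\Big(\frac{\eta^2\sqrt{\log N}}N\sum_{i<j}\Pi(\xi_i)\Pi(\xi_j)\Big).
$$
Any two of the three frequencies can serve as the summation variables. So the error term contributes $O(\eta^2N^{-2}\sqrt{\log N})=O(\vt)$ to~\eqref{eq:sharp time}.

\medskip

Now let $\tau\to0$ and $\beta\to\infty$. In the main terms, the sums converge to integrals by dominated convergence. For $k=-2\pi n/N$, we have $|\hat k|=2\pi\nu_n/N$ and
$$
\int_\mbR\frac{\hat k^2e^{-i\omega t}}{\omega^2+v^2\hat k^2}\,\frac{d\omega}{2\pi}=\frac{\pi\nu_n}{vN}\,e^{-2\pi v\nu_n|t|/N}.
$$
Substitute $t_i=Ns_i/(2\pi v)$ and $x_n=(v/\pi\nu_n)^{1/2}X_n$. For $m=2$, the main term becomes $e^{-\nu_{n_1}|s_1-s_2|}$. For $m=3$, it becomes
$$
-\eta\gamma N\cdot\frac N{2\pi v}\cdot\frac1{N^3}\Big(\frac\pi v\Big)^{3/2}\int_\mbR\prod_{i=1}^3\sqrt{\nu_{n_i}}\,e^{-\nu_{n_i}|u-s_i|}\,du.
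$$
The coefficient in front of the integral is $-\kappa$. This completes the proof of Proposition~\ref{proposition:cumulants} and of Theorem~\ref{theorem:main}.

\section{Proofs of the corollaries}\label{section:corollaries}

\subsection{Proving Corollary~\ref{corollary:levels}}

By~\eqref{eq:main}, the operator $U^*\cH U$ differs by $O(N^{-2}\log N)$ from the operator that multiplies $s_\mu\otimes s_{\mu'}$ by $|\mu|+|\mu'|+\kappa(c(\mu)+c(\mu'))$. By the min-max principle, the ordered eigenvalues of the two operators differ by the same amount. It remains to multiply by $2\pi\hbar v/N$.

\subsection{Proving Corollary~\ref{corollary:GW}}

Apply Theorem~\ref{theorem:main} with $d=A$. Since $U-J\to0$, we can replace $J$ by $U$ in the definition of the phonon states. The right-hand side of~\eqref{eq:main} divided by $|\kappa|$ is
$$
O\left(\frac{\sqrt\hbar\log N}N+\frac{|\eps^2|}{N^2}\right),
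$$
which tends to zero. So, by Duhamel's formula, we can replace $U^*\cH U$ by $\cK\otimes1+1\otimes\cK$ in the exponent. On the degree $A$ part of $\cB\otimes1$, this operator equals $A+\kappa\oH_1$. The limit is therefore $\la p_{-A},e^{-iT\oH_1}p_{-a_1}\cdots p_{-a_k}\ra$ with $\eps^2=\eps^2_\infty$, and the first claim follows from~\eqref{eq:matrix elements}.

\medskip

For $\eps_\infty=0$, we use the classical computation with hook partitions $\mu^{(j)}:=(A-j,1^j)$, as in~\cite{GJV05}. We have $p_{-A}=\sum_j(-1)^js_{\mu^{(j)}}$, $c(\mu^{(j)})=A(A-1-2j)/2$, and
$$
\sum_{j=0}^{A-1}(-y)^j\la s_{\mu^{(j)}},p_{-a_1}\cdots p_{-a_k}\ra=\frac{\prod_i(1-y^{a_i})}{1-y}.
$$
Setting $y=e^{-zA}$, we get $\la p_{-A},e^{z\cC}p_{-a_1}\cdots p_{-a_k}\ra=\prod_i\varsigma(zAa_i)/\varsigma(zA)$, and we take $z=-iT$.

\subsection{Proving Corollary~\ref{corollary:FPU}}

We have $V'(0)=0$ and $V''(0)\ge2c_0$. Choose $r_0>0$ such that $V''\ge c_0$ on $[-r_0,r_0]$. For $0<a<r_0/2$, let $0\le\phi\le1$ be a smooth function equal to $1$ on $[-a,a]$ and to $0$ outside $[-2a,2a]$. Define $\widetilde V$ by
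$$
\widetilde V''=\phi V''+(1-\phi)c_0,\qquad\widetilde V(0)=\widetilde V'(0)=0.
$$
Then $\widetilde V$ satisfies~\eqref{eq:V} and coincides with $V$ on $[-a,a]$. We have $\widetilde V\le V$ on $[-r_0,r_0]$, and $\widetilde V(r)\le c_0r^2/2+Ca|r|$ everywhere. So we can fix $a$ small enough that $\widetilde V\le V$ on $\mbR$. Let $v$, $\gamma$, $\widetilde\cH$, $\widetilde U$, $\widetilde\Psi_0$, $\widetilde\fm$ be the objects associated with $\widetilde V$. Assertion~3 holds for these $v$ and $\gamma$.

\medskip

In the units of Section~\ref{subsection:normalization}, the operator $\cH$ differs by an additive constant from
$$
\cH':=\widetilde\cH+Z,\qquad Z:=\frac N{2\pi v}\sum_j\big(V_\eta-\widetilde V_\eta\big)(r_j)\ge0.
$$
By~\eqref{eq:subgaussian}, $\int e^{tr_j}d\widetilde\fm\le e^{Ct^2}$. The $j$-th summand of $Z$ vanishes for $|r_j|\le a/\eta$ and grows at most exponentially. Since $\eta^2\le C(\log N)^{-2}$, we get
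$$
\|Z\|_{L^4(\widetilde\fm)}\le CN^2\eta^{-2}e^{-c/\eta^2}=O(N^{-10}).
$$
By~\eqref{eq:Dirichlet}, \eqref{eq:LSI}, and Gross's theorem~\cite[Section~5.2]{BGL14}, the operator $\widetilde\Psi_0^{-1}e^{-C\widetilde\cH}\widetilde\Psi_0$ is a contraction from $L^2(\widetilde\fm)$ to $L^4(\widetilde\fm)$. Hence $\|f\|_{L^4(\widetilde\fm)}\le C$ for every unit vector $f\widetilde\Psi_0$ in the image of $\widetilde U$. It follows that $Z\widetilde U=O(N^{-10})$.

\medskip

By the min-max principle, the first $\dim\cF_d$ eigenvalues of $\cH'$ and $\widetilde\cH$ differ by $O(N^{-10})$. In particular, $\cH=\cH'+O(N^{-10})$. By Theorem~\ref{theorem:main} with $d+1$ in place of $d$, all the other eigenvalues of $\widetilde\cH$ are at least $d+\frac34$. The same is then true for $\cH'\ge\widetilde\cH$. This proves assertion~1.

\medskip

Let $P$ be the projection onto $\cE_d$, and let $L:=\widetilde U^*\widetilde\cH\widetilde U$, so that $\|L\|\le d+\frac14$. We have $\cH'\widetilde U=\widetilde UL+O(N^{-10})$. Apply $1-P$, and then the inverse of $\cH'$ on $\cE_d^\perp$, whose norm is at most $(d+\frac34)^{-1}$. This gives $(1-P)\widetilde U=O(N^{-10})$. Therefore the unitary map $U:=P\widetilde U(\widetilde U^*P\widetilde U)^{-1/2}$ satisfies $U^*\cH U=L+O(N^{-10})$, and~\eqref{eq:main} for $V$ follows from~\eqref{eq:main} for $\widetilde V$.

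\end{document}
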